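\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\CalC}{\mathcal{C}}
\newcommand{\CalF}{\mathcal{F}}
\newcommand{\CalG}{\mathcal{G}}
\newcommand{\CalH}{\mathcal{H}}
\newcommand{\Yb}{\overline{Y}}
\newcommand{\Yt}{\widetilde{Y}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title[Morse functions on real De~Concini--Procesi models]
{Circle-valued Morse functions on real De~Concini--Procesi models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the real De~Concini--Procesi model of a finite Coxeter
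group has a circle-valued Morse function whose critical points all have
middle index, after passing to a finite cover in type $E$. For an
irreducible group of even rank, this function is a fibration over the
circle. The same holds, with no cover, for the maximal model of an
arbitrary real hyperplane arrangement. We deduce that the homology of
suitable finite covers of these manifolds is bounded outside the middle
degree, over every field, and we obtain structural results on pure
cactus groups. The method also produces fibrations of the right-angled
Coxeter manifolds associated to iterated edge subdivisions of
cross-polytopes, in every odd dimension.
\end{abstract}
\maketitle

\section*{Introduction}
Let $W$ be an irreducible finite Coxeter group of rank $n\geq2$. Its real
De~Concini--Procesi model $\Yb_W(\R)$ is the closed $(n-1)$-manifold
obtained from $\Pp^{n-1}(\R)$ by blowing up the fixed spaces of the
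irreducible parabolic subgroups \cite{wonderful}. Davis, Januszkiewicz
and Scott \cite{djs,djs2} showed that it is aspherical, and studied its
fundamental group, now called the pure cactus group of $W$. Its rational
cohomology was found by Etingof, Henriques, Kamnitzer and Rains
\cite{ehkr} in type $A$, and by Henderson and Rains \cite{hr} in general,
using \cite{rains}. The cohomology vanishes in degrees above $n/2$, and
for odd $n$ the Euler characteristic is nonzero with sign
$(-1)^{(n-1)/2}$. These facts come from the combinatorics of a poset of
parabolic subgroups. The aim of this paper is to show that the manifolds
themselves are concentrated in the middle dimension, in a strong
geometric sense.

A Morse function $M\to S^1$ on a closed $d$-manifold is called
\emph{perfect} if all its critical points have index $d/2$. If $d$ is
odd, this means that it is a fibration. If $d$ is even, it has
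$|\chi(M)|$ critical points, the least possible number. Our main result
(Theorem \ref{mainthm}) is that
\begin{itemize}
\item $\Yb_W(\R)$ has a perfect circle-valued Morse function if $W$ is
not of type $E$, and an explicit finite cover has one if $W$ is of type
$E$;
\item the maximal model of every essential real hyperplane arrangement,
in which all intersections of hyperplanes are blown up, has a perfect
circle-valued Morse function.
\end{itemize}
We do not know whether the cover is needed in type $E$.

Perfect circle-valued Morse functions were proposed by Battista and
Martelli \cite{bm} as the analogue, in all dimensions, of the fibrations
of $3$-manifolds. They were constructed on some hyperbolic manifolds of
dimensions $4$, $5$ and $6$ in \cite{bm,imm,im}. Asphericity alone does
not provide them, even on a finite cover \cite{aos2}. The closest
precedent for our results is the work of Avramidi, Okun and Schreve
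\cite{aos3} on right-angled Coxeter groups. They use skew fields to show
that $L^2$-homology vanishes outside the middle degree, in every
characteristic, when the nerve is an iterated edge subdivision of the
boundary of a cross-polytope. An edge subdivision corresponds to a
blow-up in codimension $2$, and our induction can be seen as a geometric
counterpart of theirs.

In Section 1 we order the hyperplanes so that they can be added one at a
time. The condition needed for this is the \emph{completeness} introduced
by Coron, Ferroni and Li \cite{cfl} in their study of Chow polynomials.
Their examples include maximal building sets and the supersolvable types
$A$ and $B$. We prove in Theorem \ref{coxeterthm} that every Coxeter type
is complete, by listing the positive roots in decreasing order of height,
and that a stronger condition holds outside type $E$.

In Section 2 we factor the map which forgets the last hyperplane into at
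most one $\Pp^1$-bundle and blow-ups of codimension $2$. Factorizations
of this kind go back to Keel \cite{keel}; see also
\cite{volodin,bhmpw,cfl}. We need to control not only the model, but also
the subvarieties which will serve as centres when later hyperplanes are
added (Proposition \ref{towerprop}).

In Section 3 we construct the Morse functions for all complete building
sets. A blow-up of codimension $2$ adds only balanced critical points to
a closed $1$-form, and a circle bundle adds critical circles, which we
remove with explicit angular forms. In Section 4 we draw consequences for
homology growth and for pure cactus groups, and we show that the
manifolds of \cite{aos3} just mentioned also have perfect circle-valued
Morse functions (Theorem \ref{edgethm}).

\section{Complete building sets}
Let $V$ be a nonzero finite-dimensional real vector space, and let
$\alpha_1,\dots,\alpha_m$ be a sequence of linear forms spanning $U=V^*$.
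We allow zero and proportional terms. A \emph{flat} is a subspace of $U$
spanned by some of the $\alpha_i$. For a flat $F$ and $0\leq k\leq m$,
let
\[ F^k=\langle\,\alpha_i \mid \alpha_i\in F,\ i\leq k\,\rangle. \]
A \emph{building set} is a set $\CalG$ of nonzero flats such that every
flat $F$ is the direct sum of the maximal elements of $\CalG$ contained
in it. These are called the \emph{factors} of $F$. We always assume that
$U\in\CalG$. Every one-dimensional flat belongs to $\CalG$, so each
$\alpha_i\in F$ lies in a factor of $F$. If two elements of $\CalG$ have
nonzero intersection, then they lie in the same factor of their sum, so
their sum belongs to $\CalG$.

For $G\in\CalG$ and $k$ such that $0\neq G^{k-1}\neq G^k$, put
\[ P_k(G)=\langle\,\alpha_i \mid \alpha_i\in G,\ i<k,\
\langle\alpha_i,\alpha_k\rangle\in\CalG\,\rangle\subseteq G^{k-1}. \]

\begin{definition}
The building set $\CalG$ is \emph{complete} if $G^k\in\CalG\cup\{0\}$ for
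all $G\in\CalG$ and all $k$. It is \emph{strongly complete} if moreover,
whenever $0\neq G^{k-1}\neq G^k$, one of the following holds:
\begin{enumerate}
\item $P_k(G)=G^{k-1}$;
\item $G^k=G$, and $P_k(G)$ is nonzero of codimension $1$ in $G^{k-1}$.
\end{enumerate}
\end{definition}

\begin{example}\label{maxex}
The maximal building set, consisting of all nonzero flats, is strongly
complete for every ordering of the forms.
\end{example}

Now let $W$ be an irreducible finite Coxeter group acting on $V$, with
root system $\Phi\subset U$ and invariant inner product $(\ ,\ )$. Its
minimal building set $\CalG_W$ consists of the flats $G$ such that the
root system $\Phi\cap G$ is irreducible. Choose $x\in V$ such that the
numbers $\alpha(x)$, for $\alpha\in\Phi$, are distinct. List the roots
with $\alpha(x)>0$ so that
\[ \alpha_1(x)>\alpha_2(x)>\dots>\alpha_m(x). \]

\begin{theorem}\label{coxeterthm}
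With this ordering $\CalG_W$ is complete. If $W$ is not of type $E$, then
$\Phi$ and $x$ can be chosen so that $\CalG_W$ is strongly complete.
\end{theorem}
\begin{proof}
Two roots which are neither proportional nor orthogonal span an element
of $\CalG_W$. Let $G\in\CalG_W$, let $\gamma$ be the first term of the
list lying in $G$, and let $\beta$ be a later one. We claim that $\beta$
spans an element of $\CalG_W$ together with some earlier root in $G$.

Consider the simple roots of $\Phi\cap G$ determined by $x$. If
$(\beta,\delta)<0$ for one of them, then the reflection $s_\delta\beta$
comes before $\beta$, and
$\langle\beta,s_\delta\beta\rangle=\langle\beta,\delta\rangle\in\CalG_W$.
So we may assume that $\beta$ is dominant for $\Phi\cap G$. The same
argument shows that $\gamma$ is dominant. Since the Coxeter graph of
$\Phi\cap G$ is connected, every simple root occurs in $\gamma$ with
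positive coefficient. Hence $(\beta,\gamma)>0$, and the claim is proved.

Thus $P_k(G)\neq0$ whenever it is defined. In that case $G^k$ is the sum
of $G^{k-1}$ and a two-dimensional element of $\CalG_W$ meeting it, so
completeness follows by induction on $k$. It also follows that the
condition for strong completeness holds if $\dim G\leq3$.

For $r=\dim G\geq4$, it is enough to check that the first $r$ roots in
$G$ form a basis, and that no two of them are orthogonal, except possibly
for one pair which includes the last. In the classical types and in type
$F_4$, take the usual roots in terms of an orthonormal basis $e_i$, and
let $e_i(x)=\epsilon^i$ with $\epsilon>0$ small.

In a classical type, let $S$ be the set of indices occurring in $G$, and
let $i=\min S$. There are two cases. Either $G$ contains exactly one of
$e_i\pm e_j$ for each $j\in S\setminus\{i\}$, and these are its first $r$
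roots; or $G$ is spanned by the $e_j$ with $j\in S$. In the second case
the first $r$ roots are the $e_i+e_j$ for $j\in S\setminus\{i\}$,
followed by $e_i$ in type $B$ and by $e_i-e_{\max S}$ in type $D$. The
requirement holds in all cases.

In types $F_4$ and $H_4$ only $G=U$ remains. In type $F_4$ the list
begins $e_1+e_2$, $e_1+e_3$, $e_1+e_4$, $e_1$. In type $H_4$ the roots
are the vertices of the $600$-cell, and we choose $x$ close to the
outward normal of a facet. The list then begins with the four vertices of
this facet, any two of which make an angle of $\pi/5$.
\end{proof}

From now on $\CalG$ is a complete building set. Put
\[ \CalG_k=\{G\in\CalG\mid G^k=G\}. \]
This is a building set for the forms $\alpha_1,\dots,\alpha_k$, and it
contains $U^k$ unless $U^k=0$. We call the elements of
$\CalG_k\setminus\CalG_{k-1}$ \emph{new at time $k$}. Such an element has
the form
\[ G=G^-\oplus\R\alpha_k,\qquad\text{where }
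G^-=G^{k-1}\in\CalG_{k-1}\cup\{0\}. \]

A \emph{step} is a pair of flats $F\subsetneq F'$ such that $F'=F+G$ for
some $G\in\CalG$. The flat $F$ is the direct sum of its intersections
with the factors of $F'$. Hence exactly one factor of $F'$ is not
contained in $F$; we denote it by $K(F,F')$. The \emph{minor} attached to
the step is the space $\bar U=F'/F$ with the forms $\bar\alpha_i$, where
$\bar\alpha_i$ is the image of $\alpha_i$ if $\alpha_i\in F'$, and is
zero otherwise. For a flat $G\subseteq F'$ write $\bar G=(G+F)/F$, and
let $\bar\CalG$ be the set of nonzero $\bar G$ with $G\in\CalG$.

\begin{lemma}\label{minorlem}
The set $\bar\CalG$ is a complete building set, and $\bar\CalG_k$
consists of the nonzero $\bar G$ with $G\in\CalG_k$ and $G\subseteq F'$.
If $K=K(F,F')$, then $\bar U^k=\overline{K^k}$.
\end{lemma}
\begin{proof}
Let $C$ be a flat between $F$ and $F'$, with factors $C_j$. Then
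$F=\bigoplus(F\cap C_j)$, so $C/F=\bigoplus\bar C_j$, and every element
of $\bar\CalG$ contained in $C/F$ lies in some $\bar C_j$. Thus
$\bar\CalG$ is a building set.

Given $\bar G\in\bar\CalG$, we may replace $G$ by $K(F,F+G)$ without
changing $\bar G$. Then every $\alpha_i\in F+G$ lies in $F$ or in $G$, so
$(\bar G)^k=\overline{G^k}$. All the statements follow.
\end{proof}

We say that the step \emph{grows at time $k$} if
$0\neq\bar U^{k-1}\neq\bar U^k$. We say that it is \emph{$k$-late} if
either $\dim F'/F=1$, or no factor of $F$ contained in $K(F,F')$ belongs
to $\CalG_k$. A $k$-late step is also $(k-1)$-late. The next lemma is the
only place where strong completeness is used.

\begin{lemma}\label{classlem}
Suppose that the step $(F,F')$ grows at time $k$. Then there is an
element $G\subseteq F'$, new at time $k$, with $G^-\not\subseteq F$. If
$\CalG$ is strongly complete and the step is $k$-late, then $G$ can be
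chosen two-dimensional.
\end{lemma}
\begin{proof}
Let $K=K(F,F')$. By Lemma \ref{minorlem} we have
$K^{k-1}\not\subseteq F$ and $\alpha_k\in K\setminus K^{k-1}$. So $G=K^k$
proves the first statement.

For the second it suffices to show that $P=P_k(K)$ is not contained in
$F$, since we can then take $G=\langle\alpha_i,\alpha_k\rangle$ for one
of the generators $\alpha_i$ of $P$ outside $F$. Suppose that
$P\subseteq F$. Then $P\neq K^{k-1}$, so $P$ is nonzero of codimension
$2$ in $K$. Since $K/(K\cap F)\cong\bar U$ has dimension at least $2$, we
get $K\cap F=P$. The factors of $P$ are therefore factors of $F$
contained in $K$. They belong to $\CalG_{k-1}$, contradicting lateness.
\end{proof}

\section{Adding one hyperplane}
For a nonzero flat $G$, let $\Pp_G=\Pp(G^*)=\Pp(V/G^\perp)$. The model
$\Yb_\CalG$ is the closure of the image of the hyperplane complement in
$\prod_{G\in\CalG}\Pp_G$. We write its points as families $([v_G])$ with
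$0\neq v_G\in G^*$. If $G'\subseteq G$, then $v_G|_{G'}$ is a multiple of
$v_{G'}$, since this is a closed condition. Put $Y_k=\Yb_{\CalG_k}$, so
that forgetting coordinates gives a tower
\[ \Yb_\CalG=Y_m\to Y_{m-1}\to\dots\to Y_0=\text{point}. \]

A \emph{chain} $\CalF$ is a sequence of flats
$0=F_0\subsetneq F_1\subsetneq\dots\subsetneq F_r=U$ whose consecutive
pairs are steps. It is \emph{$k$-late} if all these steps are. The
\emph{level} of a nonzero vector or subspace is the least $j$ such that
it lies in $F_j$.

Choose $u_j\in(F_j/F_{j-1})^*$, for $1\leq j\leq r$, so that $u_j$
vanishes on no $\alpha_i$ of level $j$. For $G\in\CalG_k$ of level $j$,
put $v_G=u_j|_G$. Let $Y_k(\CalF)$ be the closure of the set of points
$([v_G])$ obtained in this way. It is a subvariety of $Y_k$, as one sees
by extending each $u_j$ to an element of $V$ and letting $t\to0$ in
$\sum_jt^{r-j}u_j$. For the chain $0\subset U$ we get $Y_k$ itself.

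By Lemma \ref{minorlem}, deleting redundant coordinates gives an
isomorphism
\begin{equation}\label{producteqn}
Y_k(\CalF)\cong\prod_{j=1}^rY_k(F_j/F_{j-1}),
\end{equation}
where each factor is the variety $Y_k$ of the corresponding minor. So
$Y_k(\CalF)$ is nonsingular and irreducible. We call a point of
$Y_k(\CalF)$ \emph{interior} if $v_G(\alpha_i)\neq0$ whenever
$\alpha_i\in G\in\CalG_k$ and $\alpha_i$ has the same level as $G$. The
interior points form a dense Zariski-open subset.

We use the following facts from \cite[Sections 3 and 4]{wonderful}. They
hold for every building set $\CalH$ containing $U$, complete or not.
\begin{enumerate}
\item[(a)] The variety $\Yb_\CalH$ is nonsingular. The preimage of the
hyperplanes is a normal crossings divisor, with nonsingular irreducible
components $D_G$ for $G\in\CalH\setminus\{U\}$. For such $G$, the ideal
of $\Pp(G^\perp)\subset\Pp(V)$ pulls back to the ideal of
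$\sum_{G\subseteq K\neq U}D_K$.
\item[(b)] If $G$ and $G'$ are incomparable and $G+G'\in\CalH$, then
$D_G\cap D_{G'}$ is empty.
\item[(c)] If $G$ and $G'$ are the factors of $G\oplus G'$, then
$D_G\cap D_{G'}$ has codimension $2$, and is the subvariety of
$\Yb_\CalH$ attached as above to the chain
$0\subset G\subset G\oplus G'\subset U$.
\end{enumerate}

\begin{proposition}\label{towerprop}
Let $\CalF$ be a chain, let $1\leq k\leq m$, and put $B=Y_{k-1}(\CalF)$.
The projection $Y_k(\CalF)\to B$ factors as
\[ Y_k(\CalF)=X_s\to\dots\to X_1\to X_0\to B, \]
with the following properties.
\begin{enumerate}
\item If a step of $\CalF$ grows at time $k$, then $X_0\to B$ is a
$\Pp^1$-bundle. Otherwise it is an isomorphism.
\item Each $X_i\to X_{i-1}$ is the blow-up of a nonsingular subvariety
$Z_i$ of codimension $2$. This maps isomorphically onto a proper
subvariety $B_i$ of $B$, and $B_i=Y_{k-1}(\CalF_i)$ for some chain
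$\CalF_i$.
\item The $B_i$ are distinct and have the same dimension.
\item If $\CalF$ is $k$-late, then every $\CalF_i$ is $(k-1)$-late.
\end{enumerate}
\end{proposition}
\begin{proof}
In \eqref{producteqn}, only the step $(F,F')$ with
$\alpha_k\in F'\setminus F$ is affected by passing from $k-1$ to $k$.
Chains in its minor correspond to refinements of $\CalF$ within that
step. So for (1)--(3) we may assume that $\CalF$ is the chain
$0\subset U$. The forms after $\alpha_k$ play no role, and we discard
them, so that $U=U^k$. The projection is an isomorphism if $U^{k-1}=0$,
or if $\alpha_k$ is a multiple of an earlier form. We exclude these
cases.

Put $e=\R\alpha_k$ and $\CalH_0=\CalG_{k-1}\cup\{e,U\}$. List the other
elements of $\CalG_k$ as $G_1,\dots,G_s$ in order of weakly decreasing
dimension, and put $\CalH_i=\CalH_0\cup\{G_1,\dots,G_i\}$. Each $\CalH_i$
is a building set. Indeed, at most one $\CalG_k$-factor of a given flat
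contains $e$, and the others belong to $\CalG_{k-1}$. If that factor is
missing from $\CalH_i$, then it is $G_l$ for some $l>i$, and the maximal
elements of $\CalH_i$ contained in it are $G_l^-$ and $e$. Let
$X_i=\Yb_{\CalH_i}$.

If $U^{k-1}=U$, then $X_0=B$, because $\Pp_e$ is a point. Otherwise
$U=U^{k-1}\oplus e$, and the fibre of $X_0$ over a point of $B$ is the
line
\begin{equation}\label{fibreeqn}
\{\,[v_U]\mid v_U|_{U^{k-1}}=p\,v_{U^{k-1}},\ v_U(\alpha_k)=q,\
[p:q]\in\Pp^1\,\}.
\end{equation}
This proves (1). In the second case $D_e\subset X_0$ is the section
$q=0$, so in both cases $D_e$ embeds in $B$.

Fix $i\geq1$ and put $N=G_i^-$. The variety $X_i$ is the closure of the
graph of the rational map from $X_{i-1}$ to $\Pp_{G_i}$. It is therefore
the blow-up of the pull-back of the ideal of $\Pp(G_i^\perp)$, which is
the sum of the ideals of $\Pp(N^\perp)$ and $\Pp(e^\perp)$. By (a), this
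pull-back is an invertible ideal times the ideal of the scheme
$A\cap A'$, where
\[ A=\sum_{K\supseteq N,\ K\not\supseteq e}D_K,\qquad
A'=\sum_{K'\supseteq e,\ K'\not\supseteq N}D_{K'}. \]
Any $K$ and $K'$ occurring here are incomparable. Both meet $G_i$
nontrivially, so $K+K'=K+G_i+K'$ belongs to $\CalH_i$. This sum equals
$G_i$ only if $K=N$ and $K'=e$. In all other cases it belongs to
$\CalH_{i-1}$, and $D_K\cap D_{K'}=\emptyset$ by (b). Hence $A\cap A'$ is
the nonsingular subvariety $Z_i=D_N\cap D_e$.

By (c), $Z_i$ is attached to each of the chains
\[ 0\subset N\subset G_i\subset U\qquad\text{and}\qquad
0\subset e\subset G_i\subset U. \]
Let $\CalF_i$ be the first of these. From the second we see that on
$Z_i$, for every $G\in\CalH_{i-1}\setminus\{e\}$ which is new at time
$k$, the form $v_G$ vanishes on $e$ and restricts to a nonzero multiple
of $v_{G^-}$. So these coordinates are redundant, and $Z_i$ maps
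isomorphically onto $Y_{k-1}(\CalF_i)$. Applying (c) to $\CalH_0$, we
find that the image of $Z_i$ in $X_0$ is the intersection $D_N\cap D_e$
taken there. For different $i$ these are different divisors in $D_e$, and
$D_e$ embeds in $B$. This proves (2) and (3).

For (4), return to the general chain $\CalF$. The chain $\CalF_i$ is
obtained by replacing the step $(F,F')$ by
\[ F\subset F+N\subset F+G\subset F', \]
where $N,G\in\CalG$, the element $\bar G$ is new at time $k$ in the
minor, and $\bar N=(\bar G)^-$. The first of these three steps is
$k$-late, because $K(F,F+N)\subseteq K(F,F')$. The second has dimension
$1$. For the third, we have $K(F+G,F')=K(F,F')$, and every factor of
$F+G$ is either a factor of $F$ or equal to $K(F,F+G)$. The latter is not
in $\CalG_{k-1}$, since its image $\bar G$ is not in $\bar\CalG_{k-1}$.
So the third step is $(k-1)$-late.
\end{proof}

\section{Perfect closed $1$-forms}
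A zero of a closed $1$-form is \emph{balanced} if the Hessian of a local
primitive is nondegenerate of signature $0$ there. The form is
\emph{perfect} if all its zeros are balanced. By convention the zero form
on a point is perfect, and the point is a zero of it. Perfect forms pull
back to perfect forms under finite coverings. On a closed manifold, a
perfect form remains perfect after a $C^1$-small closed perturbation.

\begin{lemma}\label{blowuplem}
Let $\beta:X'\to X$ be the real projective blow-up of a smooth manifold
along a closed submanifold $Z$ of codimension $2$. Let $\eta$ be a closed
$1$-form on $X$ which is nonzero at every point of $Z$, and whose
restriction to $Z$ is perfect. Then $\beta^*\eta$ has exactly one zero
over each zero of $\eta|_Z$, and no other zeros over $Z$. These zeros are
balanced.
\end{lemma}
\begin{proof}
The exceptional divisor submerses onto $Z$, so a zero of $\beta^*\eta$ on
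it must lie over a zero of $\eta|_Z$. Near such a point write $\eta=df$,
choose a retraction onto $Z$, and let $g$ be the pull-back of $f|_Z$
under it. The function $f-g$ vanishes on $Z$ and has nonzero differential
at the point. So there are coordinates $(z,x,y)$ with $Z=\{x=y=0\}$ and
$f=g(z)+x$.

In the chart $y=ux$ of the blow-up, $f=g(z)+x$ has no critical points. In
the chart $x=uy$ we have $f=g(z)+uy$. This has one critical point, whose
Hessian is the sum of that of $g$ and a hyperbolic plane.
\end{proof}

Fix a Euclidean norm on $U$, and a unit vector $v_G\in G^*$ for each
one-dimensional $G\in\CalG$. Let $\Yt_k$ be the set of families
$(v_G)_{G\in\CalG_k}$ of unit vectors which extend these choices and
represent a point of $Y_k(\R)$. This is a regular covering of $Y_k(\R)$,
possibly disconnected, whose group is a power of $\Z/2$. We write
$\Yt_\CalG=\Yt_m$.

Let $G$ be new at time $k$, with $\dim G\geq2$. On $\Yt_k$ there is a
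smooth real function $a_G$ such that $v_G|_{G^-}=a_Gv_{G^-}$. Since
$v_G\neq0$, we can define
\[ \theta_G=\arg\bigl(a_G+\sqrt{-1}\,v_G(\alpha_k)\bigr)\in\R/2\pi\Z,
\qquad \omega_G=d\theta_G. \]
We use the same notation for the pull-backs to $\Yt_l$ with $l\geq k$. If
$\dim G=2$, then $\theta_G$ modulo $\pi$ depends only on $[v_G]$. In that
case $\omega_G$ descends to $Y_k(\R)$, where it is the pull-back of a
volume form on the circle $\Pp_G(\R)$.

\begin{lemma}\label{circlelem}
In Proposition \ref{towerprop}, suppose that the step $(F,F')$ grows at
time $k$. Let $b$ be a real interior point of $B$ lying on no $B_i$, and
let $C$ be the preimage in $\Yt_k$ of the circle of real points of
$Y_k(\CalF)$ over $b$. Let $G$ be new at time $k$, with $\dim G\geq2$.
Then $\omega_G|_C$ is nowhere zero if $G\subseteq F'$ and
$G^-\not\subseteq F$, and is identically zero otherwise.
\end{lemma}
\begin{proof}
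If $G\not\subseteq F'$, then $v_G(\alpha_k)=0$ on $Y_k(\CalF)$. If
$G\subseteq F'$ and $G^-\subseteq F$, then $a_G=0$ there. In both cases
$\theta_G$ is locally constant on $C$.

Otherwise $G\subseteq K^k$ and $G^-\subseteq K^{k-1}$, where $K=K(F,F')$.
By \eqref{fibreeqn}, the circle over $b$ is parametrized by
$[p:q]\in\Pp^1(\R)$, where $v_{K^k}$ restricts to $p\,v_{K^{k-1}}$ and
takes the value $q$ on $\alpha_k$. As $b$ is interior,
$v_{K^{k-1}}|_{G^-}=\lambda v_{G^-}$ with $\lambda\neq0$. Hence
$[a_G:v_G(\alpha_k)]=[\lambda p:q]$, where $\lambda$ is locally constant
on $C$. So $\theta_G$ is a local diffeomorphism on $C$.
\end{proof}

\begin{theorem}\label{generalthm}
Consider either of the following situations.
\begin{enumerate}
\item $\CalG$ is complete, $M=\Yt_\CalG$, and
$\CalC=\{G\in\CalG\mid\dim G\geq2\}$.
\item $\CalG$ is strongly complete, $M=\Yb_\CalG(\R)$, and
$\CalC=\{G\in\CalG\mid\dim G=2\}$.
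\end{enumerate}
Then there are nonzero integers $c_G$, whose signs may be prescribed,
such that $\sum_{G\in\CalC}c_G\omega_G$ is cohomologous to a perfect
form. In particular, $M$ has a perfect circle-valued Morse function.
\end{theorem}
\begin{proof}
Let $M_k$ be $\Yt_k$ in case (1) and $Y_k(\R)$ in case (2). Let
$M_k(\CalF)$ be the preimage in $M_k$ of the real points of $Y_k(\CalF)$.
We construct closed forms $\eta_k$ on $M_k$ by induction. Up to an exact
form, $\eta_k$ will be a combination of the $\omega_G$ with
$G\in\CalC\cap\CalG_k$, with nonzero rational coefficients of the
prescribed signs. For every $k$-late chain $\CalF$ we require:
\begin{enumerate}
\item[(i)] the restriction of $\eta_k$ to $M_k(\CalF)$ is perfect;
\item[(ii)] the zeros of this restriction lie over interior points of
$Y_k(\CalF)$, and do not lie over any $Y_k(\CalF')$ which does not
contain $Y_k(\CalF)$.
\end{enumerate}
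For $k=0$ all the varieties are points, and we take $\eta_0=0$. Suppose
that $\eta_{k-1}$ has been constructed, and write $\eta$ for it and for
all its pull-backs.

We first find the zeros of $\eta$ on $M_k(\CalF)$, for a $k$-late chain
$\CalF$. Use the notation of Proposition \ref{towerprop}. The chains
$\CalF$ and $\CalF_i$ are $(k-1)$-late, so (i) and (ii) hold for them at
time $k-1$. Let $\widehat X_i$ be the pull-back of $X_i(\R)\to B(\R)$
along the covering $M_{k-1}(\CalF)\to B(\R)$. Then $\widehat X_i$ is the
blow-up of $\widehat X_{i-1}$ along a copy of $M_{k-1}(\CalF_i)$, and
$M_k(\CalF)$ is a finite covering of $\widehat X_s$. We claim that the
zeros of $\eta$ on $\widehat X_i$ consist of
\begin{itemize}
\item the preimage of the set of zeros of $\eta$ on $M_{k-1}(\CalF)$, and
\item one balanced zero over each zero of $\eta$ on $M_{k-1}(\CalF_l)$,
for $1\leq l\leq i$.
\end{itemize}
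This is clear for $i=0$, since $X_0\to B$ is a submersion. Assume it for
$i-1$. The variety $B_i$ contains neither $B$ nor any $B_l$ with $l<i$,
by parts (2) and (3) of the Proposition. So by (ii), no zero of $\eta$ on
$\widehat X_{i-1}$ lies over $B_i$. By (i), the restriction of $\eta$ to
the centre is perfect. Lemma \ref{blowuplem} now gives the claim for $i$.

Thus $\eta$ is perfect on $M_k(\CalF)$ if no step of $\CalF$ grows at
time $k$. If a step does grow, then the zero set consists of finitely
many balanced points and finitely many circles. These circles lie over
interior points of $B$ outside the $B_i$.

We next remove the circles. On each of them, by Lemma \ref{circlelem},
the form $\omega_G$ of any $G\in\CalC$ new at time $k$ is either nowhere
zero or identically zero. By Lemma \ref{classlem}, at least one of these
forms is nowhere zero. Put
\[ \zeta=\sum_{G\in\CalC\text{ new at time }k}b_G\,\omega_G, \]
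where the $b_G$ are nonzero rational numbers of the prescribed signs,
each sufficiently small compared with those chosen before it. There are
only finitely many chains and circles, so we can ensure that the
restriction of $\zeta$ to every circle is nowhere zero.

Near such a circle, the map $M_k(\CalF)\to M_{k-1}(\CalF)$ is a
submersion with one-dimensional fibres. On a neighbourhood of the circle,
$\zeta$ is nonzero on the tangent lines to these fibres, whereas $\eta$
vanishes on them. So for $\epsilon\neq0$, the form $\eta+\epsilon\zeta$
has no zeros in this neighbourhood. Outside these neighbourhoods, its
zeros for small $\epsilon$ are perturbations of the balanced zeros of
$\eta$. Hence $\eta+\epsilon\zeta$ satisfies (i) for a small rational
$\epsilon>0$.

Finally we arrange (ii). Choose a finite-dimensional space of smooth
functions $h$ on $M_k$ whose differentials span every cotangent space.
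For small $h$, the form $\eta+\epsilon\zeta+dh$ still satisfies (i). By
nondegeneracy, each of its zeros on $M_k(\CalF)$ depends smoothly on $h$,
and the resulting map from a neighbourhood of $h=0$ to $M_k(\CalF)$ is a
submersion. The locus to be avoided is closed and nowhere dense, since it
lies over a proper closed subvariety of the nonsingular irreducible
variety $Y_k(\CalF)$. So a generic small $h$ gives the required $\eta_k$.

The chain $0\subset U$ is $m$-late, so $\eta_m$ is perfect on $M$. After
clearing denominators its periods lie in $\pi\Z$, and it is the
differential of a map $M\to\R/\pi\Z$.
\end{proof}

Combining this with Example \ref{maxex} and Theorem \ref{coxeterthm}, we
obtain the main result.

\begin{theorem}\label{mainthm}
The following manifolds have perfect circle-valued Morse functions, and
hence fibre over the circle if their dimension is odd:
\begin{enumerate}
\item $\Yb_W(\R)$, for every irreducible finite Coxeter group $W$ not of
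type $E$;
\item the finite cover $\Yt_{\CalG_W}$ of $\Yb_W(\R)$, for every
irreducible finite Coxeter group $W$;
\item $\Yb_\CalG(\R)$, where $\CalG$ is the maximal building set of any
essential real hyperplane arrangement.
\end{enumerate}
\end{theorem}

For reducible $W$ the model is the product of the models of the
components. A sum of perfect forms on the factors is perfect, so (1) and
(2) extend to that case.

In case (1) of Theorem \ref{generalthm} the function can be made
explicit. The angles $\theta_G$ determine the vectors $v_G$ recursively
and smoothly, so they embed $\Yt_k$ in a torus. The last perturbation in
the proof can therefore be made with the forms $\omega_G$ in place of
$dh$. This shows that $\sum c_G\theta_G$ is itself a perfect Morse
function for suitable integers $c_G$.

\section{Homology growth and fundamental groups}
Let $f:M\to S^1$ be a perfect Morse function on a closed connected
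manifold of dimension $d\geq1$. It has no local minimum, so it is not
null-homotopic. Lifting $f$ to a finite cover of $S^1$, we may assume
that it is surjective on fundamental groups. Let $\Sigma$ be a regular
fibre. Cutting $M$ along $\Sigma$ gives a cobordism with $|\chi(M)|$
handles, all of index $d/2$. Turning this cobordism upside down does not
change the indices.

It follows that the $j$-fold cyclic cover $M_j$ is homotopy equivalent to
a complex whose number of cells in each dimension $i\neq d/2$ is bounded
independently of $j$. Indeed, $M_j$ is obtained from $\Sigma$ by
attaching $j|\chi(M)|$ cells of dimension $d/2$, and then a cylinder
$\Sigma\times[0,1]$ along its two ends. Similarly, the infinite cyclic
cover $M_\infty$ is obtained, up to homotopy, from $\Sigma$ by attaching
cells of dimension $d/2$. There are infinitely many of these if
$\chi(M)\neq0$.

\begin{corollary}\label{growthcor}
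Let $Y$ be either $\Yb_W(\R)$, for any finite Coxeter group $W$, or the
real maximal model of an essential real arrangement. Suppose that
$d=\dim Y\geq1$. Then $Y$ has connected finite covers $M_j$, of degree
tending to infinity, such that $\dim H_i(M_j;\Bbbk)$ is bounded
independently of $j$ and of the field $\Bbbk$ for every $i\neq d/2$. The
$L^2$-Betti numbers of the universal cover of $Y$ vanish in degrees
$i\neq d/2$, and if $d$ is even the one in degree $d/2$ is $|\chi(Y)|$.
\end{corollary}
\begin{proof}
Apply the above to $Y$, or to a component of its cover in Theorem
\ref{mainthm}. This proves the first statement. The second follows by
L\"uck's argument for mapping tori \cite[Theorems 1.35 and 1.39]{luck}:
$L^2$-Betti numbers are bounded by numbers of cells, they are
multiplicative in finite covers, and their alternating sum is the Euler
characteristic.
\end{proof}

The last statement is the one predicted by the Singer conjecture. The
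first is a stronger property, which fails in positive characteristic for
some closed aspherical manifolds \cite{aos2}.

\begin{corollary}\label{groupcor}
Let $W$ be irreducible of rank $n\geq2$. Let $\Gamma$ be the pure cactus
group $\pi_1(\Yb_W(\R))$, or in type $E$ the subgroup of finite index
corresponding to a component of $\Yt_{\CalG_W}$.
\begin{enumerate}
\item If $n$ is even, then $\Gamma\cong\pi_1(\Sigma)\rtimes\Z$ for a
closed aspherical manifold $\Sigma$ of dimension $n-2$.
\item If $n=2r+1$, then no finite cover of $\Yb_W(\R)$ fibres over the
circle. There is a surjection $\Gamma\to\Z$ whose kernel is of type
$F_{r-1}$ and has infinite-dimensional rational homology in degree $r$.
\end{enumerate}
\end{corollary}
\begin{proof}
The manifold $\Yb_W(\R)$ is aspherical by \cite{djs}, so (1) follows from
the homotopy exact sequence of the fibration. For odd $n$, the formulae
of \cite[Section 2]{hr} show that $\chi(\Yb_W(\R))\neq0$ in every type.
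This excludes fibrations. It also shows that the classifying space
$M_\infty$ of the kernel has infinitely many cells of dimension $r$, and
finitely many of each other dimension. This proves (2).
\end{proof}

The Euler characteristics computed in \cite{hr} now count critical
points. For example, a perfect function on $\Yb_{H_3}(\R)$ has $15$
critical points, and for odd $n$ a perfect function on $\Yb_{B_n}(\R)$
has
\[ \frac{n!\,(n-1)!}{(\frac{n+1}{2})!\,(\frac{n-1}{2})!} \]
critical points, all of index $\frac{n-1}{2}$.

The same induction applies to right-angled Coxeter groups. For a flag
triangulation $L$ of $S^{d-1}$, let $P_L$ be the real moment-angle
manifold. This is the closed aspherical manifold obtained by reflecting
the dual cell of $L$ in its facets, using one copy of $\Z/2$ for each
facet. Its fundamental group is the commutator subgroup of the
right-angled Coxeter group with nerve $L$.

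\begin{theorem}\label{edgethm}
If $L$ is obtained from the boundary of the $d$-dimensional
cross-polytope by a sequence of edge subdivisions, then $P_L$ has a
smooth structure admitting a perfect circle-valued Morse function.
\end{theorem}
\begin{proof}
We construct $P=P_L$ together with smooth functions $x_v$ indexed by the
vertices of $L$, on which the reflections act by sign changes. For each
simplex $\sigma$ of $L$, including the empty one, the equations $x_v=0$
for $v\in\sigma$ will cut out a submanifold $P_\sigma$ transversally. We
also construct a closed form $\eta$ with rational periods which is
perfect on every $P_\sigma$, and whose zeros on $P_\sigma$ avoid $P_\tau$
for all $\tau\supsetneq\sigma$.

For the cross-polytope, take the torus $(\R/2\pi\Z)^d$, the cosines and
sines of its coordinates $\theta_i$, and $\eta=\sum d\theta_i/2\pi$.

Suppose that the edge $\{a,b\}$ is subdivided by a new vertex $c$. Put
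\[ P'=\{(p,\theta,r)\in P\times(\R/2\pi\Z)\times\R\mid
x_a(p)=r\cos\theta,\ x_b(p)=r\sin\theta\}, \]
with $x_a'=\cos\theta$, $x_b'=\sin\theta$, $x_c'=r$, and $x_v'=x_v$ for
the other vertices. The region where all $x_v'\geq0$ is obtained from the
corresponding region of $P$ by truncating the face $x_a=x_b=0$. So $P'$
is the moment-angle manifold of the subdivision.

Let $\sigma$ be a simplex of the subdivision. If $\sigma$ contains $a$ or
$b$, then $P'_\sigma$ consists of two copies of some $P_\tau$. If it
contains $c$ but neither $a$ nor $b$, then $P'_\sigma=P_\tau\times S^1$
for some $\tau$, with $\theta$ as coordinate on the circle. Otherwise
$P'_\sigma$ is a double cover of the blow-up of $P_\sigma$ along
$P_\sigma\cap P_{\{a,b\}}$, which may be empty.

By Lemma \ref{blowuplem}, the pull-back of $\eta$ is perfect on
$P'_\sigma$ in the first and third cases. In the second case, adding a
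nonzero multiple of $d\theta$ removes all zeros. So
$\eta+\epsilon\,d\theta/2\pi$ is perfect on every $P'_\sigma$ for a small
rational $\epsilon>0$. A generic exact perturbation restores the
condition on zeros, as in the proof of Theorem \ref{generalthm}.
\end{proof}

By Volodin \cite{volodin}, this covers the nerves of all flag nestohedra,
including the graph associahedra which tile the manifolds $\Yb_W(\R)$. It
also covers the barycentric subdivision of the boundary of a simplex. So
Tomei's manifolds of isospectral tridiagonal matrices, which are
commensurable with the corresponding $P_L$ (see \cite{aos3}), virtually
fibre over the circle in every odd dimension. Applying the proof of
Corollary \ref{growthcor} to Theorem \ref{edgethm} recovers the vanishing
of $L^2$-Betti numbers proved for these $P_L$ in \cite{aos3}.

In types $E_6$, $E_7$ and $E_8$, the cover enters only through Lemma
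\ref{classlem}: we cannot always remove a critical circle with a form
$\omega_G$ for which $\dim G=2$. We conjecture that in these types, too,
$\Yb_W(\R)$ itself has a perfect circle-valued Morse function.

\end{document}
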